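\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\mi}{\widetilde M}
\newcommand{\cH}{\mathcal H}
\newcommand{\oo}{\mathcal O}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\heading}[1]{\par\medskip\noindent{\bf #1}\par\smallskip}

\begin{document}

\title{Skewed Anosov flows of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure theorem for Anosov flows of codimension one in dimension at least four. Such a flow is skewed if and only if the fundamental group has an infinite cyclic normal subgroup. In that case the quotient group is hyperbolic, and the flow is described by an invariant curve filling its boundary sphere. In particular, up to time reversal, every Anosov flow on a circle bundle over a closed $3$-manifold is orbitally equivalent to one obtained by the construction of Fenley, Mann and Potrie. This extends to dimension four the theorem of Ghys on circle bundles over surfaces. The proof rests on a convergence theorem for groups that preserve a sphere-filling curve.
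\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article classifies the Anosov flows of codimension one on circle bundles of dimension at least four, and more generally all the skewed ones. It belongs to the program of understanding codimension one Anosov flows in higher dimensions.

An Anosov flow has \emph{codimension one} if one of its strong bundles is a line bundle. Reversing time if needed, we always take this to be the unstable bundle. In dimensions three and four every Anosov flow has codimension one. Two flows are \emph{orbitally equivalent} if a homeomorphism maps the oriented orbits of one to those of the other.

In dimension three, Ghys \cite{Gh1} showed that an Anosov flow on a circle bundle is orbitally equivalent to a finite cover of a geodesic flow. For higher dimensions, Verjovsky's conjecture predicted that every codimension one Anosov flow is orbitally equivalent to a suspension. Fenley, Mann and Potrie \cite{FMP} recently disproved it with flows on circle bundles over hyperbolic $3$-manifolds.

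Their construction starts from what we call a \emph{Cannon--Thurston action} of a hyperbolic group $G$. This is a minimal action $\rho$ on the circle that admits a continuous equivariant map $f:\mathbb S^1\to\partial G$. Suppose that $G=\pi_1(N)$ with $N$ closed and negatively curved. In each leaf $\{x\}\times\widetilde N$ of $\mathbb S^1\times\widetilde N$, flow along geodesics towards $f(x)$. This defines a flow $\Psi_\rho$ on the circle bundle $N_\rho=(\mathbb S^1\times\widetilde N)/G$.

These examples raise two questions. Does the theorem of Ghys persist, with the flows $\Psi_\rho$ in the role of geodesic flows? And are these flows the first members of a much larger family, as geodesic flows are in dimension three?

To make the second question precise, lift a codimension one flow to the universal cover and let $\cH$ be the space of weak stable leaves. The flow is \emph{$\R$-covered} if $\cH$ is a line. It is \emph{skewed} if, in addition, no weak unstable leaf meets all the weak stable leaves. Geodesic flows of hyperbolic surfaces and the flows $\Psi_\rho$ are skewed. In dimension three there are also skewed flows on graph manifolds \cite{HT} and on hyperbolic manifolds \cite{Fe1}. We show that nothing of this kind happens in higher dimensions.

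\begin{main}
Let $\Phi$ be a codimension one Anosov flow on a closed connected manifold $M$ of dimension $n+1\geq4$. The following are equivalent.
\begin{enumerate}
\item $\Phi$ is skewed.
\item $\pi_1(M)$ has an infinite cyclic normal subgroup.
\item Some homeomorphism of $\cH$ other than the identity commutes with a finite index subgroup of $\pi_1(M)$.
\end{enumerate}
When they hold, there is an infinite cyclic normal subgroup $\langle h\rangle$ such that $G=\pi_1(M)/\langle h\rangle$ is hyperbolic, with boundary a sphere of dimension $n-1$. The action of $G$ on the circle $\cH/\langle h\rangle$ is a Cannon--Thurston action. If $f:\cH\to\partial G$ is the lift of its equivariant map, the orbit space of the lifted flow is equivariantly homeomorphic to
$$\Omega=\{(x,\xi)\in\cH\times\partial G\ :\ \xi\neq f(x)\}.$$
The action of $\pi_1(M)$ on $\cH$ determines $\Phi$ up to orbital equivalence.
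\end{main}

For circle bundles this gives the analogue of the theorem of Ghys.

\begin{theorem}\label{bundles}
Let $N$ be a closed connected manifold of dimension $n\geq3$.
\begin{enumerate}
\item If a circle bundle over $N$ carries a codimension one Anosov flow $\Phi$, then $N$ is aspherical and $\pi_1(N)$ is hyperbolic. If $N$ is negatively curved, then $\Phi$ is orbitally equivalent to some $\Psi_\rho$.
\item Suppose that $N$ is real hyperbolic. Then $\rho\mapsto\Psi_\rho$ induces a bijection from the Cannon--Thurston actions of $\pi_1(N)$, up to conjugacy and automorphisms of $\pi_1(N)$, to the orbital equivalence classes of codimension one Anosov flows on circle bundles over $N$.
\end{enumerate}
In particular, if a circle bundle over a closed $3$-manifold $N$ carries any Anosov flow, then $N$ is hyperbolic, and the flow or its reverse is orbitally equivalent to some $\Psi_\rho$.
\end{theorem}

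The next consequence requires no hypothesis on the leaf space or on the fundamental group.

\begin{corollary}\label{self}
Let $\Phi$ be a codimension one Anosov flow on a closed connected manifold of dimension at least four. Every self orbital equivalence of $\Phi$ that is homotopic to the identity has a positive iterate preserving each orbit.
\end{corollary}

\heading{Sketch of the proof of the Main theorem}

We follow the method that Barbot and Fenley \cite{BF} developed for free Seifert pieces in dimension three. They let the fiber act on the leaf space, find an axis for it, and pass to the quotient circle. After dividing by a further symmetry of finite order, they recognize a convergence group. They then recover the flow from the action on its orbit space.

In our setting the axis is the whole leaf space, but the action on the circle is not a convergence action. Also, under hypothesis (1) there is no fiber to begin with. There is only a translation of $\cH$ that commutes with the group and that might have no power in it.

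The translation keeps all the stable leaves at finite distance from each other, so they share one sphere at infinity $S$. The forward endpoints of the leaves trace a closed curve that fills $S$. The key step is Theorem \ref{conv}, which says that such an invariant curve forces the action on $S$ to be a discrete convergence action when $\dim S\geq2$. To prove it we count disjoint chains of arcs of the curve that join two continua. This number is invariant, is finite for disjoint continua, and is large for continua that almost touch. Discreteness then forces a power of the translation to lie in $\pi_1(M)$, and this power is the fiber.

\heading{What was previously known}

In dimension three, Barbot \cite{Ba2} extended the theorem of Ghys to Seifert manifolds, and the pieces of toroidal manifolds are treated in \cite{Ba2,BF}. The translation attached to a skewed flow is due to Barbot \cite{Ba1} and Fenley \cite{Fe1}. Thurston \cite{Th} showed how such a translation identifies the boundaries of the leaves. Self orbital equivalences homotopic to the identity were described in \cite{BG}.

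In higher dimensions, Verjovsky's conjecture holds under assumptions of volume preservation and regularity \cite{Gh2,Si}. The paper \cite{FMP} proves that every $\Psi_\rho$ is a topological Anosov flow. It also gives a smooth model when the base is real hyperbolic and the multiple points of $f$ have measure zero. We use this result for the converse direction of Theorem \ref{bundles}(2), and we remove its measure hypothesis in Proposition \ref{smooth}. We know of no earlier theorem showing that an abstract Anosov flow must be of this form.

Invariant sphere-filling curves go back to Cannon and Thurston \cite{CT}. Fenley \cite{Fe2} constructed them for quasigeodesic pseudo-Anosov flows, and Calegari and Loukidou \cite{CL} classified those that map every arc to a disk with its endpoints on the boundary. We assume nothing about the images of arcs. Our count of chains is inspired by Cannon's combinatorial modulus \cite{Ca} and by the use of continua to control cross-ratios in \cite{BK}.

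\heading{What remains open}

We do not classify all codimension one flows. We do not decide whether they are all $\R$-covered in dimension at least four. Nor do we decide whether an $\R$-covered flow that is not skewed must be a suspension, as it must in dimension three. It would also be good to know whether every Cannon--Thurston action of a closed hyperbolic $3$-manifold group is a finite cover of one coming from a quasigeodesic pseudo-Anosov flow.

\section{Background}

Throughout, $\Phi$ is a codimension one Anosov flow on a closed connected manifold $M$ of dimension $n+1\geq4$, and $\Gamma=\pi_1(M)$. We also write $\Phi$ for the lifted flow on $\mi$. Stable and unstable leaves are the weak ones in $\mi$ unless stated otherwise. We write $L_x$ for the stable leaf corresponding to $x\in\cH$, and $x(p)$ for the leaf through $p$. The orbit space of the lifted flow is $\oo$.

\heading{Leaf space and orbit space}

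We use the following classical facts \cite{Ve,BM,FH}.

\smallskip\noindent(B1) The space $\cH$ is a simply connected $1$-manifold, possibly non Hausdorff. Each $L_x$ is closed and divides $\mi$ into two components. A curve transverse to the stable foliation meets each leaf at most once.

\smallskip\noindent(B2) The manifolds $\mi$ and $\oo$ are homeomorphic to $\R^{n+1}$ and $\R^n$, and the flow makes $\mi\to\oo$ a principal $\R$-bundle. In particular $\Gamma$ is torsion free.

\smallskip\noindent(B3) Since $\dim M\geq4$, the flow is transitive. So periodic orbits are dense in $M$, and so is every weak stable or weak unstable leaf. The same holds in every finite cover. In particular $\Gamma$ acts minimally on $\cH$.

\smallskip\noindent(B4) If $\gamma\neq1$ preserves $L_x$, it preserves exactly one orbit in $L_x$, and moves it by a time $T\neq0$. If $T>0$, then $x$ is an attracting fixed point of $\gamma$ in $\cH$, and the iterates of $\gamma^{-1}$ contract all the orbits of $L_x$ to the invariant one. In particular $\Gamma$ acts faithfully on $\cH$.

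\smallskip
Orient $\cH$, and let $\Gamma^+$ be the subgroup preserving the orientation. Let $x^-$ and $x^+$ be the two components of $\cH-\{x\}$. By (B1), the intersection of two intervals of $\cH$ is connected. Moreover,
\begin{equation}\label{sides}
\text{if $y\in x^+$ and $x\in y^+$, then $x^-\cap y^-=\emptyset$,}
\end{equation}
and likewise with the signs exchanged.

\begin{lemma}\label{minimal}
\begin{enumerate}
\item If a group acts minimally on a connected space, so does every finite index subgroup.
\item A nondecreasing map $\R\to\R$ that commutes with a minimal group of increasing homeomorphisms is a homeomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The frontier of a closed set invariant under the subgroup is nowhere dense and has finitely many translates. Their union is closed, invariant and nowhere dense, hence empty.

(2) The set where the map is locally constant is open and invariant. If it were nonempty, the map would be constant and its value would be a global fixed point. So the map is strictly increasing. Its image is invariant and hence dense, so it is continuous and onto.
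\end{proof}

\heading{Geometry of the stable leaves}

We use freely the basic theory of Gromov hyperbolic spaces \cite{GH}. Choose a continuous metric on $M$ for which the Anosov splitting is orthogonal, the flow has unit speed, and $\|D\Phi^t|_{E^s}\|\leq e^{-\lambda t}$ for $t\geq0$, with $\lambda>0$. Give each leaf its path metric. The next lemma is well known, and we include the argument since it is usually stated in dimension three.

\begin{lemma}\label{leaves}
The leaves $L_x$ are uniformly Gromov hyperbolic, and their orbits are geodesics. All the orbits in $L_x$ have the same forward endpoint in $\partial L_x$, and every other boundary point is the backward endpoint of exactly one of them. The boundary is a sphere of dimension $n-1$.
\end{lemma}

\begin{proof}
Let $W\cong\R^{n-1}$ be a strong stable leaf in $L_x$. The flow identifies $L_x$ with $\R\times W$. The first coordinate, which we call the height, is $1$-Lipschitz. So orbits are geodesics.

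For $p,q\in L_x$, let $t(p,q)$ be the least height, at or above those of $p$ and $q$, at which their orbits are within distance $1$ in the level set. Let $\eta(p,q)$ be the path that follows the orbit of $p$ up to this height, crosses over, and descends to $q$. It has bounded diameter if $p$ and $q$ are within distance $1$. Exponential contraction gives
$$t(p,q)\leq\max\{t(p,r),t(r,q)\}+\lambda^{-1}\log2 .$$
Above height $t(p,r)$ the orbits of $p$ and $r$ stay within distance $1$, and similarly for $q$ and $r$. So $\eta(p,q)$ lies in a uniform neighborhood of $\eta(p,r)\cup\eta(r,q)$. By \cite[Proposition 3.1]{Bo2}, applied to a net, these two properties imply that $L_x$ is hyperbolic and that the paths $\eta(p,q)$ are close to geodesics, with uniform constants.

Fix $p$ and let $q_j$ go to infinity. If $t(p,q_j)\to\infty$, then $q_j$ tends to the common forward endpoint. If $t(p,q_j)$ is bounded, the $W$-coordinates of $q_j$ subconverge to some $w$, and $q_j$ subconverges to the backward endpoint of the orbit of $w$. Distinct orbits diverge in the past. The same description shows that the resulting bijection from the one-point compactification of $W$ to $\partial L_x$ is continuous. It is therefore a homeomorphism.
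\end{proof}

\heading{Triples and conical points}

Let a group act on a sphere $S$, and let $\Theta$ be the space of ordered triples of distinct points of $S$. Bowditch \cite{Bo1} proved that if the action on $\Theta$ is properly discontinuous and cocompact, then the group is hyperbolic and $S$ is equivariantly homeomorphic to its boundary.

A point $\xi\in S$ is \emph{conical} if there are group elements $g_j$ and points $a\neq b$ such that $g_j\xi\to a$, and $g_j\to b$ uniformly on compact subsets of $S-\{\xi\}$. In that case $g_j^{-1}\to\xi$ uniformly on compact subsets of $S-\{b\}$. This definition does not presuppose a convergence action.

\section{Actions on the circle}

In this section $S$ is a round sphere of dimension at least two, and all actions are by homeomorphisms.

\subsection{The period of an invariant curve}

We first construct the analogue of the finite order symmetry used in \cite{BF}.

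\begin{lemma}\label{period}
Let a group $\Lambda$ act on $S$, and minimally on $\R$. Let $f:\R\to S$ be continuous and equivariant, and suppose that it maps some compact interval onto $S$. There is an increasing homeomorphism $\tau$ of $\R$, with $\tau(x)>x$, such that:
\begin{enumerate}
\item for $x\leq y$, we have $f([x,y])=S$ if and only if $y\geq\tau(x)$;
\item $\gamma\tau\gamma^{-1}=\tau$ if $\gamma\in\Lambda$ is increasing, and $\gamma\tau\gamma^{-1}=\tau^{-1}$ if it is decreasing;
\item $f\circ\tau=f$;
\item a homeomorphism $\sigma$ of $\R$ that commutes with a finite index subgroup of $\Lambda$ and satisfies $f\circ\sigma=f$ is a power of $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The given interval has translates arbitrarily far to the right. So for each $x$ there is a least $y$ with $f([x,y])=S$, which we call $\tau(x)$. The map $\tau$ is nondecreasing, satisfies $\tau(x)>x$, and commutes with the increasing elements of $\Lambda$. By Lemma \ref{minimal} it is a homeomorphism. This gives (1), and (2) follows from (1).

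For (3), let $x<x'<\tau(x)$. Since $\tau(x)<\tau(x')$, some point $\xi$ lies outside $f([x',\tau(x)])$. By (1), $\xi$ belongs to both $f([x,x'])$ and $f([\tau(x),\tau(x')])$. Letting $x'$ tend to $x$ gives $f(x)=f(\tau(x))$.

For (4), compose $\sigma$ with a power of $\tau$ so that $0\leq\sigma(0)<\tau(0)$. The fixed set of $\sigma$ is invariant under a minimal group, so it is empty or all of $\R$. If it is empty, then $\sigma$ is conjugate to a translation, and $f([0,\sigma(0)])=f(\R)=S$. This contradicts (1).
\end{proof}

\subsection{A convergence theorem}

Let $C$ be a circle and $f:C\to S$ a continuous surjection. Let $\operatorname{Aut}(f)$ be the closed subgroup of $\Homeo(C)\times\Homeo(S)$ consisting of the pairs intertwined by $f$. It acts faithfully on $C$.

\begin{theorem}\label{conv}
Let $G<\operatorname{Aut}(f)$. Suppose that $G$ acts minimally on $C$ and that every point of $S$ is conical for $G$. Then $G$ acts properly discontinuously on $\Theta$.
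\end{theorem}

We keep these hypotheses for the rest of the section. An \emph{$m$-chain} from $E\subset S$ to $F\subset S$ is a sequence of closed arcs $I_1,\dots,I_r$ of $C$, with $r\leq m$, such that $f(I_1)$ meets $E$, $f(I_r)$ meets $F$, and $f(I_i)$ meets $f(I_{i+1})$ for all $i<r$. Two chains are \emph{disjoint} if each arc of one is disjoint from each arc of the other. Let $\nu_m(E,F)$ be the supremum of the sizes of families of pairwise disjoint $m$-chains from $E$ to $F$. This number is invariant under $\operatorname{Aut}(f)$.

\begin{lemma}\label{upper}
If $E$ and $F$ are disjoint compact sets, then $\nu_m(E,F)<\infty$.
\end{lemma}

\begin{proof}
Each chain contains an arc whose image has diameter at least $\dist(E,F)/m$. By uniform continuity of $f$, the length of such an arc is bounded below. The circle contains only boundedly many disjoint arcs of that length.
\end{proof}

\begin{lemma}\label{lower}
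For each $\xi\in S$ there is $m$ with the following property. Let $E_k$ and $F_k$ be continua of diameter at least $\delta>0$, whose distances to $\xi$ tend to zero. Then $\nu_m(E_k,F_k)\to\infty$.
\end{lemma}

\begin{proof}
Take $g_j,a,b$ as in the definition of a conical point. Choose a round hypersphere $\Sigma$ separating $a$ from $b$. Choose $\epsilon>0$ so that its closed $\epsilon$-neighborhood $A$ misses $a$ and $b$. Cover $C$ by $m$ closed arcs whose images have diameter less than $\epsilon$. The images that meet $\Sigma$ cover it and lie in $A$. Since $\dim S\geq2$, the set $\Sigma$ is connected. Hence any two points of $\Sigma$ are joined by an $m$-chain whose image lies in $A$.

Put $\Sigma_j=g_j^{-1}\Sigma$ and $A_j=g_j^{-1}A$. The sets $A_j$ converge to $\xi$. For large $j$ they miss $\xi$, and $\Sigma_j$ separates $\xi$ from the complement of the ball $B(\xi,\delta/3)$. After passing to a subsequence, this holds for all $j$ and the $A_j$ are pairwise disjoint.

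Fix $J$. For large $k$, the continuum $E_k$ has a point on the same side as $\xi$ of each of $\Sigma_1,\dots,\Sigma_J$. It also has a point outside $B(\xi,\delta/3)$. So it meets all these hypersurfaces, and so does $F_k$. For each $j\leq J$, pulling back a chain by $g_j$ gives an $m$-chain from $E_k$ to $F_k$ with image in $A_j$. These $J$ chains are disjoint because their images are.
\end{proof}

\begin{lemma}\label{equi}
Let $g_k\in\operatorname{Aut}(f)$. Suppose that there are triples $\theta_k$ such that both $\theta_k$ and $g_k\theta_k$ converge in $\Theta$. Then the sequence $g_k$ is equicontinuous on $S$ and on $C$.
\end{lemma}

\begin{proof}
Suppose it is not equicontinuous on $S$. Along a subsequence, there are $\xi_k$ and $\eta_k$ tending to a common point $\xi$, with $g_k\xi_k\to\xi'$ and $g_k\eta_k\to\eta'\neq\xi'$. Two of the coordinates of $\theta_k$, say $a_k$ and $b_k$, have limits different from $\xi$. Let $a'\neq b'$ be the limits of $g_ka_k$ and $g_kb_k$.

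After exchanging $a_k$ and $b_k$ if necessary, the sets $\{\xi',a'\}$ and $\{\eta',b'\}$ are disjoint. As $\dim S\geq2$, they lie in the interiors of disjoint continua $E$ and $F$. For large $k$, the continuum $g_k^{-1}E$ contains $\xi_k$ and $a_k$, while $g_k^{-1}F$ contains $\eta_k$ and $b_k$. By Lemma \ref{lower}, for some $m$,
$$\nu_m(E,F)=\nu_m(g_k^{-1}E,g_k^{-1}F)\longrightarrow\infty .$$
This contradicts Lemma \ref{upper}.

The set where $f$ is locally constant is open and $G$-invariant, so it is empty by minimality. By compactness, arcs of length at least $\epsilon$ have images of diameter bounded below in terms of $\epsilon$. If $I_k$ are arcs with lengths tending to zero, then the diameter of $f(g_kI_k)=g_kf(I_k)$ tends to zero. Hence so does the length of $g_kI_k$. This is equicontinuity on $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
Let $\bar G$ be the closure of $G$. Let $K\subset\Theta$ be compact. By Lemma \ref{equi}, applied to elements and to their inverses, and by Ascoli's theorem, the set $\{g\in\bar G: gK\cap K\neq\emptyset\}$ is compact. So $\bar G$ is locally compact, and it suffices to show that it is discrete.

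Suppose that its identity component $G_0$ is nontrivial. The set of points of $C$ fixed by $G_0$ is closed, $G$-invariant and proper, hence empty. Each orbit of $G_0$ in $C$ is then connected and not a point. It contains an open arc, so it is open by homogeneity. Therefore $G_0$ is transitive on $C$, and hence on $S$.

The orbit maps of a transitive action of a second countable locally compact group on a compact Hausdorff space are open. It follows that $f$ is an open map. The image of a short open arc is then a nonempty open set of small diameter, whose frontier has at most two points. There is no such set in a sphere of dimension at least two.

Thus $\bar G$ is totally disconnected, and by van Dantzig's theorem it has a compact open subgroup. A compact group of circle homeomorphisms is conjugate into $O(2)$, so it is finite if it is totally disconnected. Hence $\bar G$ is discrete.
\end{proof}

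\section{Model flows}

\subsection{The construction}\label{model}

Let $G$ act properly discontinuously and cocompactly by isometries on a complete, simply connected, negatively curved manifold $X$. Let $\rho$ be a Cannon--Thurston action of $G$. Its map is onto, since $G$ acts minimally on $\partial X=\partial G$. We also write $f:\R\to\partial X$ for the lift of this map.

Let $\Gamma_\rho$ be the group of pairs consisting of an element $g\in G$ and a lift of $\rho(g)$ to $\R$. It acts properly discontinuously and cocompactly on $\R\times X$. It commutes with the flow that moves $(x,z)$ at unit speed along the geodesic from $z$ to $f(x)$. If $\Gamma_\rho$ is torsion free, the quotient is a closed manifold with a flow $\Psi_\rho$. For $G=\pi_1(N)$ and $X=\widetilde N$, this is the flow on $N_\rho$ introduced in \cite{FMP}.

Recording $x$ and the backward endpoint of the geodesic makes $\R\times X$ a principal $\R$-bundle over
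$$\Omega=\{(x,\xi)\in\R\times\partial X\ :\ \xi\neq f(x)\}.$$

\subsection{Recovering a flow from its orbit space}

The next lemma is the classical averaging argument, used in \cite{Gh1,Ba1,BF}.

\begin{lemma}\label{average}
Let $Y_1$ and $Y_2$ be connected manifolds that are principal $\R$-bundles over the same space $\Omega$, with flows $\Phi_1$ and $\Phi_2$. Let $\Gamma$ act on both by bundle automorphisms, freely, properly discontinuously and cocompactly, inducing the same action on $\Omega$. Suppose that some $\gamma\in\Gamma$ fixes a point of $\Omega$ and moves both fibers over that point forward. Then the flows on $Y_1/\Gamma$ and $Y_2/\Gamma$ are orbitally equivalent.
\end{lemma}

\begin{proof}
The pullback of $Y_2$ to $Y_1$ descends to a principal $\R$-bundle over $Y_1/\Gamma$. A section of it gives a continuous equivariant map $F_0:Y_1\to Y_2$ over $\Omega$. This map is proper, since both actions are proper and cocompact. Write
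$$F_0(\Phi_1^tp)=\Phi_2^{u(p,t)}F_0(p).$$
Then $u$ is a continuous $\Gamma$-invariant cocycle. By properness and cocompactness, $|u(p,t)|\to\infty$ as $t\to\infty$, uniformly in $p$. So for large $T$ the function $u(\cdot,T)$ has constant sign. Take $T$ to be a large multiple of the time by which $\gamma$ moves its invariant fiber in $Y_1$. On that fiber the sign is positive. Hence $u(\cdot,T)\geq c>0$.

Define
$$F(p)=\Phi_2^{v(p)}F_0(p),\qquad v(p)=\frac1T\int_0^Tu(p,s)\,ds .$$
Then $F(\Phi_1^tp)=\Phi_2^{w(t)}F_0(p)$, where $w(t)=\frac1T\int_t^{t+T}u(p,s)\,ds$. We have $w'(t)=u(\Phi_1^tp,T)/T\geq c/T$. Thus $F$ is an increasing homeomorphism on each fiber. It descends to a continuous bijection between the compact quotients, which is the required equivalence.
\end{proof}

\subsection{Smooth models}

We use \cite[Theorem 1.2]{FMP} in the following form. Let $N$ be a closed real hyperbolic manifold and $\rho$ a Cannon--Thurston action of $\pi_1(N)$. Then $\Psi_\rho$ is a topological Anosov flow whose weak stable foliation is the horizontal one. If the points with more than one preimage under $f$ have Lebesgue measure zero, then $\Psi_\rho$ is orbitally equivalent to a smooth Anosov flow.

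\begin{proposition}\label{smooth}
Let $N$ be a closed real hyperbolic manifold of dimension at least three. For every Cannon--Thurston action $\rho$ of $G=\pi_1(N)$, the flow $\Psi_\rho$ is orbitally equivalent to a smooth Anosov flow.
\end{proposition}

\begin{proof}
Apply Lemma \ref{period} to $\Gamma_\rho$. By item (4), the deck translation of $\R\to\mathbb S^1$ is $\tau^k$ for some $k\geq1$. So $G$ has a Cannon--Thurston action $\rho_0$ on $C=\R/\langle\tau\rangle$, and $\Psi_\rho$ is the lift of $\Psi_{\rho_0}$ to a $k$-fold cover. It suffices to treat $\rho_0$. By item (1), its map $f_0$ sends no proper closed arc onto the sphere $S=\partial\widetilde N$.

The multiple points of $f_0$ form a countable union of sets $Z=f_0(I)\cap f_0(J)$, where $I$ and $J$ are disjoint closed arcs. Suppose that one such $Z$ has positive measure. Let $r$ be a geodesic ray ending at a density point of $Z$. The visual measure of $Z$ seen from $r(j)$ tends to $1$. Choose $g_j\in G$ so that $g_jr(j)$ stays in a compact set. Then the measure of $S-g_jZ$ tends to zero.

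Along a subsequence, the arcs $g_jI$ and $g_jJ$ have Hausdorff limits, and both limits are mapped onto $S$ by $f_0$. So both limits are the whole circle. This is impossible for two sequences of disjoint arcs. Hence the multiple points have measure zero, and the theorem quoted above applies to $\rho_0$.
\end{proof}

\section{Leaf space and orbit space of a skewed flow}

We return to an arbitrary codimension one Anosov flow $\Phi$ in dimension at least four.

\subsection{A translation of the leaf space}

\begin{proposition}\label{skew}
If $\Phi$ is skewed, there is a homeomorphism $\sigma\neq\mathrm{id}$ of $\cH$ commuting with $\Gamma^+$.
\end{proposition}

\begin{proof}
Identify $\cH$ with $\R$. The stable leaves met by the unstable leaf of $p$ form an interval $(\alpha(p),\beta(p))$, possibly infinite. The function $\beta$ is lower semicontinuous, constant on unstable leaves, and $\Gamma^+$-equivariant.

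The set $\{\beta=+\infty\}$ is a $G_\delta$, and by (B3) it is empty or dense. The same is true of $\{\alpha=-\infty\}$. These sets are disjoint because $\Phi$ is skewed. By Baire's theorem one of them is empty. Reversing the orientation if necessary, we assume that $\beta$ is finite everywhere.

Again by Baire's theorem, $\beta$ is bounded above on some nonempty open set. The points near which $\beta$ is bounded above form an open $\Gamma^+$-invariant union of unstable leaves. By (B3) this set is all of $\mi$.

Let $\gamma\in\Gamma^+-\{1\}$ fix a leaf $x_0$. The fixed set of $\gamma$ in $\R$ is closed. It has no largest element: if $y$ is fixed and $q$ lies on the invariant orbit in $L_y$, then $\beta(q)>y$ is fixed too. So the fixed set is unbounded above. Choose a fixed point $y$ that bounds $\beta$ near a point of the invariant orbit in $L_{x_0}$. By (B4), every orbit in $L_{x_0}$ has an image under a power of $\gamma$ that passes through this neighborhood. Hence $\beta\leq y$ on all of $L_{x_0}$.

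Define $\sigma(x)=\sup_{L_x}\beta>x$. This map is nondecreasing. Indeed, if $x<x'$, an unstable leaf through $L_x$ either meets $L_{x'}$ or has $\beta\leq x'$. The map commutes with $\Gamma^+$ and is finite at the translates of $x_0$, so it is finite everywhere. By Lemma \ref{minimal} it is a homeomorphism.
\end{proof}

The next statement replaces the construction of the axis of the fiber in \cite{BF}. Here minimality forces every leaf to lie on the axis.

\begin{proposition}\label{axis}
Let $\sigma\neq\mathrm{id}$ be a homeomorphism of $\cH$ commuting with a finite index subgroup $\Gamma_0$ of $\Gamma$. Then $\cH$ is a line and $\sigma$ has no fixed point.
\end{proposition}

\begin{proof}
We may assume that $\Gamma_0\subset\Gamma^+$. Suppose that $\sigma$ has a fixed point. Then its fixed points are dense. For any open interval $I$, the set $I\cap\sigma(I)$ is connected and dense in $I$, so it equals $I$. Thus $\sigma^{-1}$ maps $I$ to itself and fixes a dense subset, so it is the identity on $I$. This contradicts $\sigma\neq\mathrm{id}$.

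We claim that on some interval, the side of $x$ containing $\sigma(x)$ is constant. Let $I$ be an open interval. If some $x\in I$ has $\sigma(x)\in I$, the claim holds near $x$. Otherwise the connected set $\sigma(I)$ lies on one side of each $x\in I$. If it lies in $x^+$, the same is true at all lower points of $I$. This proves the claim.

The $\Gamma_0$-translates of any open interval cover $\cH$. So, after choosing the orientation, $\sigma(x)\in x^+$ for all $x$. Then $\sigma$ preserves the orientation, since otherwise $\sigma(\sigma(x))\in\sigma(x)^-$. In the same way, the side of $x$ containing $\sigma^{-1}(x)$ is independent of $x$.

Suppose that $\sigma^{-1}(x)\in x^+$ for all $x$. By \eqref{sides}, the sets $x^-$ and $\sigma(x^-)$ are always disjoint. Take a maximal open interval $I$ in $\cH$, and let $V$ be the increasing union of the open sets $x^-$ for $x\in I$. Suppose that $y\in\overline V-V$. An interval around $y$ meets both sides of every sufficiently high $x\in I$, so it contains a terminal segment of $I$. It then extends $I$, which is impossible. Hence $V=\cH$. So some $x^-$ contains both a point and its preimage under $\sigma$, a contradiction. We conclude that $\sigma^{-1}(x)\in x^-$ for all $x$.

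Finally, suppose that $y_1\neq y_2$ are not separated in $\cH$. They are common limits of a monotone sequence. If it is increasing, then $y_1\in y_2^-$ and $y_2\in y_1^-$. By \eqref{sides}, the open sets $y_1^+$ and $y_2^+$ are disjoint. They contain $\sigma(y_1)$ and $\sigma(y_2)$, which are not separated. This is a contradiction. If the sequence is decreasing, use $\sigma^{-1}$ instead. So $\cH$ is Hausdorff, and hence a line.
\end{proof}

For the rest of this section we fix such a $\sigma$ and identify $\cH$ with $\R$. We also fix a compact set $P\subset\mi$ whose $\Gamma$-translates cover $\mi$.

\subsection{The common sphere at infinity}

\begin{lemma}\label{sphere}
For any leaves $x,y$, a nearest point map $q_{xy}:L_x\to L_y$ is a quasi-isometry. Its constants, and the distance by which it moves points in $\mi$, are bounded when $x$ and $y$ range over a compact interval. The boundary maps identify all the $\partial L_x$ with one sphere $S$, on which $\Gamma$ acts.
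\end{lemma}

\begin{proof}
First, points of one leaf that are at bounded distance in $\mi$ are at uniformly bounded distance in the leaf. If not, we can translate a sequence of counterexamples so that the pairs converge. The two limit points lie in one leaf, since $\cH$ is Hausdorff. Push a leafwise path between them to the nearby leaves. By (B1) this gives paths of bounded length joining the pairs, a contradiction.

The functions $p\mapsto\dist(p,L_{\sigma^{\pm1}x(p)})$ are locally bounded and $\Gamma_0$-invariant, so they are bounded by some $D$. If $y$ lies between $x$ and $\sigma^k(x)$, then $L_y$ separates the corresponding leaves. So every point of $L_x$ is within $|k|D$ of $L_y$.

Since leaves are geodesic spaces, these two facts show that $q_{xy}$ and $q_{yx}$ are coarsely Lipschitz and coarsely inverse to each other, with the stated uniformity. They also show that these maps are compatible with composition and with $\Gamma$ up to bounded error. So the boundary maps are exactly compatible.
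\end{proof}

\begin{lemma}\label{cocompact}
The action of $\Gamma$ on $\R\times\Theta$ is cocompact, and every point of $S$ is conical for $\Gamma$.
\end{lemma}

\begin{proof}
Given $(x,\theta)$, let $p$ be a center of the ideal triangle in $L_x$ with vertices $\theta$. Choose $\gamma$ with $\gamma p\in P$. Then $\gamma x$ lies in the compact set $x(P)$. Applying $q_{\gamma x,0}$, we see that $\gamma\theta$ has a center in a fixed bounded subset of $L_0$. Such triples form a relatively compact subset of $\Theta$.

Now let $\xi\in S$, and let $r$ be a geodesic ray in $L_0$ ending at $\xi$. Choose $\gamma_j$ with $\gamma_jr(j)\in P$. The maps $Q_j=q_{\gamma_j0,0}\circ\gamma_j$ are uniform quasi-isometries of $L_0$. They induce $\gamma_j$ on $S$, and the points $Q_jr(j)$ stay in a bounded set.

Along a subsequence, $\gamma_j\xi\to a$ and $Q_jr(0)\to b\in S$. We have $a\neq b$, because the uniform quasigeodesics $Q_j\circ r$ all cross a bounded set. For $\eta$ in a compact subset of $S-\{\xi\}$, the geodesic from $r(j)$ to $\eta$ passes within a bounded distance of $r(0)$. Applying $Q_j$ shows that $\gamma_j\eta\to b$, uniformly in $\eta$.
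\end{proof}

\subsection{Identifying the orbit space}

Let $f(x)\in S$ be the forward endpoint of the orbits in $L_x$. Let $e(p)\in S$ be the backward endpoint of the orbit of $p$. Both maps are equivariant.

\begin{lemma}\label{orbitspace}
The maps $f$ and $e$ are continuous, and $e$ is constant on unstable leaves. The map $p\mapsto(x(p),e(p))$ induces a homeomorphism from $\oo$ onto $\Omega=\{(x,\xi):\xi\neq f(x)\}$.
\end{lemma}

\begin{proof}
Let $p_k\to p$. The images in $L_0$ of the orbits of $p_k$ are uniform quasigeodesics. By Lemma \ref{sphere} and the first step of its proof, they stay within a fixed distance of the image of the orbit of $p$, over time intervals that exhaust $\R$. So their endpoints converge. This proves continuity.

Two orbits in one unstable leaf are backward asymptotic, so they have the same backward endpoint in $S$. By Lemma \ref{leaves}, the map $\oo\to\Omega$ is bijective. It is a homeomorphism by invariance of domain.
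\end{proof}

Suppose that $\gamma\neq1$ fixes a leaf $x$. It acts on $L_x$ as an isometry translating a geodesic. So it has exactly two fixed points in $S$, an attracting one $\gamma^+$ and a repelling one $\gamma^-$. By (B4),
\begin{equation}\label{fixed}
f(x)=\gamma^+\ \text{ if $x$ is attracting for $\gamma$},\qquad f(x)=\gamma^-\ \text{ if $x$ is repelling}.
\end{equation}

\begin{lemma}\label{fills}
We have $f\circ\sigma=f$, and $f$ maps a compact interval onto $S$.
\end{lemma}

\begin{proof}
Choose an increasing $\gamma\in\Gamma_0$ with an attracting fixed leaf $x$. Then $\sigma(x)$ is another attracting fixed leaf, so $f(\sigma(x))=\gamma^+=f(x)$ by \eqref{fixed}. The same equality holds on the $\Gamma_0$-orbit of $x$, which is dense. So $f\circ\sigma=f$, and $f(\R)$ is the image of a compact interval.

Between $x$ and $\sigma(x)$ there is a repelling fixed leaf of $\gamma$, where $f$ takes the value $\gamma^-$. So the compact invariant set $f(\R)$ has at least two points. Given $\xi\in S$, take $\gamma_j$ and $b$ showing that $\xi$ is conical, and pick $\eta\in f(\R)-\{b\}$. Then $\gamma_j^{-1}\eta\to\xi$, so $\xi\in f(\R)$.
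\end{proof}

\section{Proof of the Main theorem}\label{proofmain}

Condition (1) implies (3) by Proposition \ref{skew}. Condition (2) also implies (3): a generator of the normal subgroup is centralized by a subgroup of index at most two, and it acts nontrivially on $\cH$ by (B4). We now assume (3) and prove all the other statements.

By Proposition \ref{axis}, $\cH$ is a line. By Lemma \ref{fills}, we can apply Lemma \ref{period} to $\Gamma$ and $f$. Let $\tau$ be the resulting translation. Lemma \ref{fills} applies to every homeomorphism as in (3). Therefore:
\begin{equation}\label{centralizer}
\begin{gathered}
\text{the homeomorphisms of $\cH$ that commute with some}\\
\text{finite index subgroup of $\Gamma$ are exactly the powers of $\tau$.}
\end{gathered}
\end{equation}

\heading{The flow is skewed}

On an unstable leaf, $e$ takes a constant value $\xi$. This leaf meets no $L_x$ with $f(x)=\xi$. Since $f$ is onto, there is such an $x$. This proves (1).

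\heading{Finding the fiber}

The group $\Gamma$ acts minimally on the circle $C=\R/\langle\tau\rangle$, and $f$ descends to a continuous surjection $f_0:C\to S$. Let $G$ be the image of $\Gamma$ in $\operatorname{Aut}(f_0)$. By Lemma \ref{leaves}, $S$ is a sphere of dimension $n-1\geq2$. By Lemma \ref{cocompact}, all its points are conical. So Theorem \ref{conv} shows that $G$ acts properly discontinuously on $\Theta$. This action is cocompact by Lemma \ref{cocompact}. By Bowditch's theorem, $G$ is hyperbolic and $\partial G=S$.

Fix $\theta\in\Theta$. By Lemma \ref{cocompact}, there are $\gamma_j\in\Gamma$ such that the points $\gamma_j(\tau^j(0),\theta)$, for $j\geq1$, stay in a compact subset of $\R\times\Theta$. The $\gamma_j$ have finitely many images in $G$, by proper discontinuity. But infinitely many of them are distinct in $\Gamma$, since $\tau^j(0)\to\infty$. So the kernel of $\Gamma\to G$ is nontrivial.

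This kernel consists of the elements that act on $\R$ as powers of $\tau$. As $\Gamma$ acts faithfully on $\R$, the kernel is infinite cyclic. It is generated by an element $h$ acting as $\tau^k$ for some $k\geq1$. This proves (2).

The action of $G$ on $\R/\langle h\rangle$ is minimal, and $f$ descends to this circle. So it is a Cannon--Thurston action. The description of the orbit space is Lemma \ref{orbitspace}.

\heading{The action on the leaf space determines the flow}

Let $\Phi'$ be a second codimension one Anosov flow. Suppose that an isomorphism of fundamental groups and a homeomorphism of leaf spaces conjugate the two actions. The manifolds are aspherical, so they have the same dimension, and the above applies to $\Phi'$.

By \eqref{centralizer}, the isomorphism matches the subgroups $\langle h\rangle$. So it identifies the two groups $G$ and their boundaries. By \eqref{fixed}, the two maps $f$ agree at the periodic leaves, and hence everywhere. Thus both lifted flows are principal $\R$-bundles over the same $\Omega$. By (B4), an element with an attracting fixed leaf moves the invariant orbit in that leaf forward for both flows. Lemma \ref{average} gives the orbital equivalence. This proves the Main theorem. \qed

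\medskip
The same argument compares $\Phi$ with the model flows.

\begin{proposition}\label{tomodel}
In the situation of the Main theorem, let $\rho$ be the action of $G$ on $\cH/\langle h\rangle$. Suppose that $G$ acts properly discontinuously and cocompactly by isometries on a complete, simply connected, negatively curved manifold $X$. Then $\Phi$ is orbitally equivalent to $\Psi_\rho$.
\end{proposition}

\begin{proof}
The group $\Gamma_\rho$ of Section \ref{model} is naturally isomorphic to $\Gamma$, so it is torsion free. Both $\mi$ and $\R\times X$ are principal $\R$-bundles over $\Omega$. Let $\gamma$ have an attracting fixed leaf $x$. It fixes $(x,\gamma^-)\in\Omega$ and moves the corresponding orbit of $\Phi$ forward. It translates its axis in $X$ towards $\gamma^+=f(x)$, so it also moves the corresponding model orbit forward. Apply Lemma \ref{average}.
\end{proof}

\section{Circle bundles, symmetries and examples}

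\heading{Circle bundles}

\begin{proof}[Proof of Theorem \ref{bundles}]
(1) Let $M\to N$ be the bundle. Since $M$ is aspherical, $\pi_i(N)=0$ for $i\geq3$, and $\pi_2(N)$ is the kernel of the map $\pi_1(\mathbb S^1)\to\Gamma$. If this kernel were nontrivial, $\widetilde N$ would be a finite dimensional $K(\mathbb Z,2)$, which is impossible. So $N$ is aspherical, and the fiber generates an infinite cyclic normal subgroup $\langle h_1\rangle$ of $\Gamma$.

The Main theorem applies. By \eqref{centralizer}, $h_1$ acts as a power of $\tau$, so it lies in $\langle h\rangle$. The finite group $\langle h\rangle/\langle h_1\rangle$ embeds in the torsion free group $\pi_1(N)$, so it is trivial. Hence $G=\pi_1(N)$, and this group is hyperbolic. If $N$ is negatively curved, apply Proposition \ref{tomodel} with $X=\widetilde N$.

(2) By Proposition \ref{smooth}, each $\Psi_\rho$ is orbitally equivalent to an Anosov flow. Orbital equivalences preserve weak stable foliations. So this flow has codimension one, and its leaf space is $\R$ with the action of $\Gamma_\rho$.

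If two actions $\rho$ and $\rho'$ agree up to conjugacy and an automorphism, the actions of $\Gamma_\rho$ and $\Gamma_{\rho'}$ on $\R$ are conjugate. By the Main theorem the flows are equivalent. Conversely, an orbital equivalence conjugates the actions on the leaf spaces. It matches the fiber subgroups, since we showed in (1) that these are the intrinsically defined subgroups $\langle h\rangle$. So it conjugates $\rho$ to $\rho'$ up to an automorphism. The correspondence is onto by (1).

Finally, let $n=3$. Every Anosov flow on $M$ has codimension one up to time reversal. By (1), $N$ is a closed aspherical $3$-manifold whose fundamental group contains no $\mathbb Z^2$. By the geometrization theorem it is hyperbolic, and (1) applies again.
\end{proof}

\begin{remark}
Cannon's conjecture states that a hyperbolic group with boundary $\mathbb S^2$ acts properly discontinuously and cocompactly by isometries on $\mathbb H^3$. A proof has recently been announced \cite{OA}. Granting it, Proposition \ref{tomodel} shows that every skewed Anosov flow in dimension four is orbitally equivalent to a model flow on a quotient of $\R\times\mathbb H^3$. None of our theorems depends on this.
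\end{remark}

\heading{Self orbital equivalences}

\begin{proof}[Proof of Corollary \ref{self}]
The equivalence has a lift $\eta$ commuting with $\Gamma$. Let $\sigma$ be the homeomorphism that $\eta$ induces on $\cH$. If $\sigma$ is the identity, put $\eta'=\eta$. Otherwise the Main theorem applies, and $\sigma=\tau^j$ for some $j$ by \eqref{centralizer}. In that case put $\eta'=h^{-j}\eta^k$, where $h$ acts as $\tau^k$.

In both cases $\eta'$ is a lift of a positive iterate of the equivalence. It commutes with $\Gamma^+$ and preserves every stable leaf. By the uniqueness in (B4), it preserves every lift of a periodic orbit. These are dense in the Hausdorff space $\oo$, so $\eta'$ preserves every orbit.
\end{proof}

\heading{Examples}

Quasigeodesic pseudo-Anosov flows on closed hyperbolic $3$-manifolds give Cannon--Thurston actions \cite{Fe2}. This includes the suspension flow of any closed fibered hyperbolic $3$-manifold \cite{CT}. So the class of flows described by the Main theorem is nonempty in dimension four, and a single manifold can carry infinitely many of them \cite[Corollary 1.4]{FMP}.

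In the other direction, a non-elementary hyperbolic group has no infinite cyclic normal subgroup. So no closed negatively curved manifold of dimension at least four carries a skewed codimension one Anosov flow.

The bound on the dimension is sharp. Many closed hyperbolic $3$-manifolds carry skewed Anosov flows \cite{Fe1}. They satisfy conditions (1) and (3) of the Main theorem, but not (2). For these flows $S$ is a circle, so the set $\Sigma$ in Lemma \ref{lower} consists of two points. It is the connectedness of $\Sigma$ that produces the fiber in higher dimensions.

\end{document}
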